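\documentclass{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof} }{\hfill $\Box$ \end{trivlist}}
\newenvironment{dfn}{\begin{trivlist}\item[]{\bf Definition}\em\ }{\end{trivlist}}
\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remark} }{\end{trivlist}}
\newenvironment{que}{\begin{trivlist}\item[]{\bf Question} }{\end{trivlist}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
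\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\tH}{\widetilde{\mathrm{H}}}
\newcommand{\Kt}{K^{\mathrm{top}}}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\NS}{NS}

\begin{document}

\title{Noncommutative K3 surfaces, their periods,\\ and hyperk\"ahler moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every projective hyperk\"ahler manifold of K3$^{[n]}$-type is a moduli space of Bridgeland stable objects on a noncommutative K3 surface, meaning a smooth and proper dg category with the Serre functor and Hochschild cohomology of a K3 surface. It follows that the period of a generalized K3 surface, in the sense of Hitchin, is the period of a noncommutative K3 surface with a stability condition whenever it is orthogonal to a positive definite sublattice of rank two.
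\end{abstract}

\section{Introduction}

A K3 surface $S$ has twenty moduli, but its derived category has twenty-two. The two extra directions are visible in Hitchin's generalized complex geometry~\cite{hitchin}. A generalized Calabi-Yau structure on $S$ has a period $\varphi\in\rH^{\bullet}(S,\C)$, and these periods fill out a $22$-dimensional domain (Huybrechts~\cite{huybrechts05}). The same directions are visible in Toda's deformations of categories and Fourier-Mukai transforms~\cite{toda}, though only to first order. Sawon~\cite{sawon} compared the two pictures along explicit families. He pointed out that a global theory was missing on the categorical side, and asked for an analogue of the derived category attached to a generalized complex manifold. In this article we construct a smooth and proper category with period $\varphi$, together with a Bridgeland stability condition, for every $\varphi$ satisfying the natural analogue of projectivity.

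The problem has a counterpart in hyperk\"ahler geometry. Polarized manifolds of K3$^{[n]}$-type have twenty moduli, while those which are moduli spaces of sheaves on K3 surfaces have only nineteen. One expects all of them to be moduli spaces once the surface is allowed to be noncommutative (see Macr\`i and Stellari~\cite{ms} for this circle of ideas). We prove that this is so, and we deduce the statement about periods from it.

Several cases were known. Twisted K3 surfaces suffice when the Picard number is at least four (see Prieto-Monta\~nez~\cite{prieto}). The Kuznetsov components of cubic fourfolds~\cite{blms,blmnps} and of Gushel-Mukai varieties~\cite{ppz} account for infinitely many locally complete families, but their Mukai lattices always contain a copy of $A_2$ or $A_1^{\oplus2}$ in the algebraic part. For manifolds of Kummer type, Bayer, Perry, Pertusi, and Zhao treat an open subset of the polarized moduli spaces by deforming categories along with their stability conditions (see Pertusi's survey~\cite{pertusi}). We understand that Macr\`i, Perry, and Stellari have a similar programme for the general member of a polarized family of K3$^{[n]}$-type, but we have not seen a written account.

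The closest earlier work is that of Markman and Mehrotra~\cite{mm}, which was made unconditional in~\cite{mmv}. They saw that $D^b(S)$ can be recovered from a comonad on the derived category of a moduli space $M$ of sheaves on $S$, and that this comonad deforms with $M$. Using twistor lines and Verbitsky's ergodicity theorem~\cite{verbitsky}, they attached a category of comodules to every $M$ of Picard number at most $20$. It has Serre functor $[2]$ and satisfies the axioms of a triangulated category other than the octahedral axiom. Their theorem does not provide a dg enhancement, a Mukai lattice, or a t-structure. Guo and Zhang~\cite{gz} recently used the same comonad to prove a derived Torelli theorem for cubic fourfolds.

We adopt the strategy of Markman and Mehrotra, working with the adjoint monad $F$. We show directly that $F$ is unobstructed, and that its modules form a smooth and proper dg category. The main new step is the construction of a stability condition, which is carried out on each category separately and involves no deformation of t-structures. The functor $F$ fails to be right exact by just one degree. Because $F\circ F$ is a sum of shifts of $F$, this failure can be repaired by tilting $\mathrm{Coh}(M)$. There is a smallest and a largest such tilt, and both induce bounded t-structures on the modules. A further tilt, lying between these two, is the heart of the stability condition.

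\section{Statement of results}

We work over $\C$, and we write $\mathsf{H}:=\C\oplus\C^{22}[-2]\oplus\C[-4]$ for the Hochschild cohomology of a K3 surface, regarded as a graded vector space.

\begin{dfn}
A noncommutative K3 surface is a smooth and proper dg category $\cA$, pretriangulated and idempotent complete, whose Serre functor is isomorphic to $[2]$ as a bimodule and which has $HH^{\bullet}(\cA)\cong\mathsf{H}$.
\end{dfn}

\noindent
Unlike~\cite{ms}, we do not require $\cA$ to be a semiorthogonal component of the derived category of a variety. The Mukai lattice $\tH(\cA,\Z)$ is Blanc's topological K-group $\Kt_0(\cA)$ modulo torsion~\cite{blanc}. It carries the pairing $-\chi$ and the Hodge filtration coming from periodic cyclic homology, which we place in weight two (cf.\ Perry~\cite{perry}). That this defines a Hodge structure is part of what we prove. We write $N(\cA)$ for the sublattice of classes of type $(1,1)$.

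Let $\tL:=U^{\oplus4}\oplus E_8(-1)^{\oplus2}$. For $M$ of K3$^{[n]}$-type, Markman~\cite[Section~9]{markman11} defined a primitive embedding $\rH^2(M,\Z)\subset\tL$, canonical up to $O(\tL)$. It is preserved by parallel transport, and for moduli spaces of sheaves it is inverse to the Mukai map. Declaring the orthogonal complement to be of type $(1,1)$ gives a Hodge structure $\tL(M)$.

\begin{thm}
\label{main}
Let $M$ be a projective hyperk\"ahler manifold of K3$^{[n]}$-type, $n\geq2$. There exists a dg category $\cA$ with the following properties:
\begin{enumerate}
\item $\cA$ is a noncommutative K3 surface,
\item there is a Hodge isometry $\tH(\cA,\Z)\cong\tL(M)$, so that $\rH^2(M,\Z)\cong v^{\perp}$ for a primitive class $v\in N(\cA)$ with $v^2=2n-2$, and the numerical Grothendieck group of $\cA$ has finite index in $N(\cA)$,
\item $\cA$ admits a Bridgeland stability condition $\sigma$ which has the support property with respect to $N(\cA)$, and whose central charge has negative definite kernel,
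\item every $\sigma$-semistable object of class $v$ is stable, and $M\cong M_{\sigma}(v)$; more precisely, the stack of these objects, with the phase fixed, is a $\mathbb{G}_m$-gerbe over $M$.
\end{enumerate}
\end{thm}

By a period we mean a class $\varphi\in\tL\otimes\C$ with $\varphi^2=0$ and $(\varphi,\bar{\varphi})>0$. We call it polarizable if $N_{\varphi}:=\varphi^{\perp}\cap\tL$ contains a positive definite sublattice of rank two. For a complex K3 surface this is equivalent to projectivity.

\begin{thm}
\label{periods}
For every polarizable period $\varphi$ there is a noncommutative K3 surface $\cA$ and an isometry $\tH(\cA,\Z)\cong\tL$ taking $\tH^{2,0}(\cA)$ to $\C\varphi$. Moreover, suppose that the real and imaginary parts of $\Omega\in N_{\varphi}\otimes\C$ span a positive two-plane, and that $\Omega$ is orthogonal to no $(-2)$-class of $N_{\varphi}$. Then $(\Omega,-)$ or $(\bar{\Omega},-)$ is the central charge of a stability condition on $\cA$.
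\end{thm}

\noindent
Section~3 isolates the properties of the kernel $F$ that we need, and Section~4 produces such a kernel on every projective $M$ of Picard number at most $20$. Parts (1) and (2) of Theorem~\ref{main} are proved in Section~5, and parts (3) and (4) in Section~6. Theorem~\ref{periods} is deduced in Section~7.

\section{Fourier-Mukai kernels}

\subsection{Modular kernels}

Fix $n\geq2$ and put $r:=2n-2$. Let $M$ be a manifold of K3$^{[n]}$-type, not necessarily projective, with Beauville-Bogomolov form $q$. Its integral cohomology is even and torsion-free~\cite{markman07}, and $\rH^{\bullet}(M,\cO)=\C[h]/(h^{n+1})$ with $h$ in degree two.

Let $\theta$ be a \v{C}ech two-cocycle on $M$ with values in the $r$th roots of unity. Since it is locally constant, $\theta$ extends to all small deformations of $M$, and $\theta$-twisted bundles have Hermitian metrics, connections, and rational Chern classes. Since $\rH^3(M,\Z)=0$, there is a smooth $\theta$-twisted line bundle; let $\beta\in\frac{1}{r}\rH^2(M,\Z)$ be its first Chern class. Every $\theta$-twisted sheaf $G$ satisfies
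\begin{equation}
\label{c1}
c_1(G)\in\rk(G)\beta+\rH^2(M,\Z).
\end{equation}
The Chern character identifies twisted topological K-theory with the lattice
$$\Kt(M,\theta):=e^{\beta}\ch K^0(M)\subset\rH^{\bullet}(M,\Q),$$
on which the Euler form is unimodular. When $M$ is projective we pass freely between analytic and algebraic twisted sheaves.

By a kernel we mean a perfect complex on $M\times M$ twisted by $\theta^{-1}\boxtimes\theta$. We use the same letter for a kernel and for its integral transform from the first factor to the second, and we write convolution as juxtaposition. The unit is $\one:=\cO_{\Delta}$, and we regard $h$ as a morphism $\one\rightarrow\one[2]$. Let $\tau$ exchange the factors of $M\times M$, and put $\mathsf{P}:=\bigoplus_{i=0}^{n-1}\C[-2i]$.

\begin{dfn}
A modular kernel is a kernel $F$ with morphisms $\eta:\one\rightarrow F$ and $\mu:FF\rightarrow F$ such that:
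\begin{enumerate}
\item[(a)] $K:=F[-2n]$ has rank $-r$ and $c_1(K)=0$, its cohomology sheaves satisfy $\cH^2(K)\cong\cO_{\Delta}$ and $\cH^i(K)=0$ for $i>2$, and $\tau^*K^{\vee}\cong K[2]$,
\item[(b)] $\Ext^{\bullet}(\one,F)\cong\mathsf{H}\otimes\mathsf{P}$ and $\Ext^{\bullet}(F,F)\cong\mathsf{H}\otimes\mathsf{P}\otimes\mathsf{P}$ as graded vector spaces,
\item[(c)] $\mu\circ\eta F=\id_F$, and the morphisms $\mu\circ Fh^iF$ together give an isomorphism $FF\rightarrow\bigoplus_{i=0}^{n-1}F[2i]$.
\end{enumerate}
\end{dfn}

\noindent
The duality in (a) says that $F[2-2n]$ is right adjoint to $F$. Put $E:=\cH^1(K)$ and $E_y:=E|_{\{y\}\times M}$.

\begin{lem}
\label{shape}
There is an exact triangle $E[-1]\rightarrow K\rightarrow\cO_{\Delta}[-2]$, and $E$ is locally free of rank $r$ away from $\Delta$. Near a point of $\Delta$, $K$ is represented by a complex
\begin{equation}
\label{local}
\cO\longrightarrow\cO^{\oplus2n}\longrightarrow\cO
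\end{equation}
in which the entries of each map generate the ideal of $\Delta$. The sheaf $E_y$ is reflexive, has $c_1=0$, and fails to be locally free exactly at $y$. The only cohomology sheaves of $F(\cO_y)[1-2n]$ are $E_y$ in degree $0$ and $\cO_y$ in degree $1$.
\end{lem}

\begin{prf}
Represent $K$ near a point by a minimal free complex. By (a) it vanishes above degree two, and its term in degree two has rank one or zero according as the point lies on $\Delta$ or not. Duality gives the corresponding statements in degrees $\leq0$, and the rank of $K$ determines the middle term. The last map of (\ref{local}) has cokernel $\cO_{\Delta}$, and by duality so does the transpose of the first. This proves the first two sentences.

The triangle restricts to $\{y\}\times M$, because $\cO_{\Delta}$ is flat over the first factor. Near $y$, the sheaf $E_y$ is the quotient by $\cO$ of a second syzygy of $\cO_y$. As $2n\geq4$, it has depth exactly two at $y$. It is therefore reflexive but not locally free.
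\end{prf}

We will twice meet the following situation. Let $M$ be projective, and let $R$ be a dg functor with target the derived category of $(M,\theta)$, with left adjoint $L$ and counit $\epsilon$. Consider the transformation
$$\psi:=(\epsilon\circ Lh^iR)_i:LR\longrightarrow\bigoplus_{i=0}^{n-1}\id[2i].$$
If $\psi$ is an isomorphism, then for endofunctors $\Phi$ and $\Psi$ of the source, adjunction gives
\begin{align}
\RHom(\one,RL)&\cong\RHom(LR,\id)\cong\RHom(\id,\id)\otimes\mathsf{P},\label{adj1}\\
\RHom(R\Phi L,R\Psi L)&\cong\RHom(LR\Phi LR,\Psi)\cong\RHom(\Phi,\Psi)\otimes\mathsf{P}\otimes\mathsf{P}.\label{adj2}
\end{align}
In (\ref{adj2}), the natural map from $\RHom(\Phi,\Psi)$ is the inclusion of the summand indexed by $1\otimes1$.

\subsection{Compactified Jacobians}

Let $S$ be a K3 surface whose Picard group is generated by an ample class $H$ with $H^2=r$. Let $M_0$ be the moduli space of stable sheaves with Mukai vector $(0,H,0)$. This is a compactified Jacobian of the linear system $|H|$, and a projective manifold of K3$^{[n]}$-type. A twisted universal sheaf $\cG$ on $S\times M_0$ defines a functor
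$$R_0:D^b(S)\longrightarrow D^b(M_0,\theta)$$
with left adjoint $L_0$ and right adjoint $R_0^!$. Put $F:=R_0L_0$, $K:=F[-2n]$, and $P_x:=\cG_x^{\vee}[1]$. The derived fibre of $R_0(a)$ at $x$ is $\RHom(P_x,a)[1]$. Hence $L_0(\cO_x)=P_x[2n-1]$, and the fibre of $K$ at $(y,x)$ is $\RHom(P_x,P_y)$.

We normalize $\cG$ as follows. Choose $r$th roots of the transition functions of $\det K|_{\{y\}\times M_0}$, and tensor $\cG$ with the resulting twisted line bundle. Since $K$ has rank $-r$, this determinant becomes trivial, and $\theta$ now takes values in the $r$th roots of unity.

\begin{prp}
\label{seed}
The monad $F=R_0L_0$ is a modular kernel.
\end{prp}

\begin{prf}
The statements in (a) about the relative Ext complex $K$ are standard consequences of stability and Serre duality (see~\cite[Section~1.3]{mm} or~\cite{markman20}). The normalization makes $c_1(K)$ vanish on the second factor, and duality makes it vanish on the first. Properties (b) and (c) will follow from (\ref{adj1}) and (\ref{adj2}) once we know that $\psi$ is an isomorphism.

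Addington, Donovan, and Meachan~\cite[Theorem~A]{adm} proved that $R_0$ is a $\mathbb{P}^{n-1}$-functor. In particular $R_0^!R_0\cong\bigoplus_{i=0}^{n-1}\id[-2i]$, and on the cohomology sheaves of its kernel the monad structure is the ring structure of $\rH^{\bullet}(\mathbb{P}^{n-1})$. The class $h$ induces a map $\id[-2]\rightarrow R_0^!R_0$, which acts on the second cohomology sheaf by a scalar.

Suppose that this scalar is zero. Then the map factors through the unit, so $hR_0=R_0u$ for some $u\in HH^2(S)$. Since $\Ext^4(\cO(H),\cO(H))=0$, the class $h^2$ acts by zero on $R_0(\cO(H))$. But this object has rank $r$, so the action has trace $rh^2\neq0$. The scalar is therefore nonzero, and $1,h,\ldots,h^{n-1}$ induce an isomorphism $\bigoplus\id[-2i]\rightarrow R_0^!R_0$. Passing to left adjoints gives $\psi$.
\end{prf}

Identify $\tL$ with the topological K-theory of $S$, and put $v:=[P_x]$. Its Mukai vector is $(0,H,0)$. We have $\rk R_{0*}a=(v,a)$ and $c_1(R_{0*}v)=0$. By the theorem of Mukai, O'Grady, and Yoshioka~\cite{yoshioka}, the map
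\begin{equation}
\label{mukai}
c_1\circ R_{0*}:v^{\perp}\longrightarrow\rH^2(M_0,\Z)
\end{equation}
is a Hodge isometry.

\begin{lem}
\label{lattice}
The map $R_{0*}:\tL\rightarrow\Kt(M_0,\theta)$ is injective with saturated image, $L_{0*}$ is surjective, and $\beta$ has order $r$ modulo $\rH^2(M_0,\Z)$.
\end{lem}

\begin{prf}
Suppose that $R_{0*}a$ is divisible by a prime $p$. Then $p$ divides $(v,a)$. Since $v$ is primitive, we can change $a$ by an element of $p\tL$ so that it lies in $v^{\perp}$. By (\ref{mukai}) it is then divisible by $p$. This proves the first claim. The second follows because $L_{0*}$ is adjoint to $R_{0*}$ with respect to unimodular forms.

Finally, if $(v,a)=1$ then $\beta$ is congruent to $c_1(R_{0*}a)$. This class corresponds under (\ref{mukai}) to $a-v/r$, which has order $r$ modulo $v^{\perp}$.
\end{prf}

\section{Deformation theory}

\subsection{Deformations of the kernel}

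Let $\cM\rightarrow B$ be the Kuranishi family of $M_0$, with fibres $M_t$. The base is a ball of dimension $21$. The next result is close to the deformation theorem of~\cite{mm}, but our proof does not use hyperholomorphic sheaves.

\begin{prp}
\label{deform}
After shrinking $B$, the kernel $F$ extends to a twisted perfect complex on $\cM\times_B\cM$ whose restriction to each $M_t\times M_t$ is a modular kernel.
\end{prp}

\begin{prf}
Write $X:=M_0\times M_0$, and let $h_1,h_2\in\rH^2(X,\cO)$ be the two pull-backs of $h$. We begin with an observation:
\begin{equation}
\label{criterion}
\mbox{if $o\in\Ext^2(F,F)$ satisfies $o\circ\eta=0$ and $\mathrm{tr}(o)=0$, then $o=0$.}
\end{equation}
Indeed, composition with $\eta$ maps $\Ext^2(F,F)$ onto $\Ext^2(\one,F)$, since $f=\mu\circ Ff\circ\eta$. By (b) these spaces have dimensions $24$ and $23$. The kernel contains $(h_1-h_2)\id_F$, whose trace $-r(h_1-h_2)$ is nonzero, so it is spanned by this element.

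We now run Kuranishi's argument. The family $M_t\times M_t$ is given by a Beltrami differential $\xi(t)$ on $X$ which is holomorphic in $t$ and tangent to $\Delta$. The operator $\bar{\partial}_t:=\bar{\partial}-\xi(t)\lrcorner\,\partial$ on $A^{0,\bullet}(X)$ has square zero. Represent $K$ by a bounded complex $(V,d)$ of twisted vector bundles, and choose $(1,0)$-connections $\nabla$ on its terms. Let $\mathfrak{g}:=A^{0,\bullet}(X,\mathcal{E}nd\,V)$, with its total grading and the differential $\delta:=[\bar{\partial}+d,-]$. This is an elliptic complex computing $\Ext^{\bullet}(F,F)$; let $\mathsf{G}$ be its Green operator. For $a\in\mathfrak{g}^1$ put
$$D_t:=\bar{\partial}+d-\xi(t)\lrcorner\,\nabla+a.$$
Then $D_t^2\in\mathfrak{g}^2$ has the form $\delta a+N(t,a)$, where
$$N(t,a)=c(t)-[\xi(t)\lrcorner\,\nabla,a]+a^2\qquad\mbox{and}\qquad c(0)=0.$$
By the implicit function theorem in H\"older spaces, the equation $a=-\delta^*\mathsf{G}N(t,a)$ has a unique small solution $a(t)$ for small $t$. It is holomorphic in $t$, and smooth by elliptic regularity. For this choice $Q(t):=D_t^2=(1-\delta\delta^*\mathsf{G})N$ is orthogonal to the image of $\delta$.

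We claim that $Q=0$. If not, let $Q_k$ be its lowest order Taylor term, of degree $k$, and let $\mathfrak{m}$ be the maximal ideal of $0\in B$. The identity $[D_t,Q]=0$ gives $\delta Q_k=0$. Hence the coefficients of $Q_k$ are harmonic, and it suffices to check that their classes satisfy the two conditions in (\ref{criterion}).

For the first, note that $\Ext^{\bullet}(\one,F)=\rH^{\bullet}(\Delta,K|_{\Delta})$ and that $D_t$ restricts to $\Delta$. Since $\Ext^1(\one,F)=0$ and $D_t^2\equiv0$ modulo $\mathfrak{m}^k$, a representative of $\eta$ extends order by order to some $\eta(t)$ with $D_t\eta(t)\equiv0$ modulo $\mathfrak{m}^k$. The degree $k$ part of the equation $Q\eta(t)=D_t(D_t\eta(t))$ shows that $Q_k\eta$ is exact.

For the second, the supertrace of $Q$ is the square of the operator induced by $D_t$ on the trivial line bundle $\det V$. It thus equals $\bar{\partial}_t\alpha(t)$ for a $(0,1)$-form $\alpha(t)$. It vanishes modulo $\mathfrak{m}^k$ and $\rH^1(X,\cO)=0$, so after changing $\alpha(t)$ by a $\bar{\partial}_t$-exact form we have $\alpha(t)\equiv0$ modulo $\mathfrak{m}^k$. The supertrace of $Q_k$ is therefore $\bar{\partial}$-exact. This proves the claim.

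A flat superconnection is locally gauge equivalent to a complex of holomorphic vector bundles~\cite{block,bsw}. So $D_t$ defines a twisted perfect complex $K_B$ on $\cM\times_B\cM$ extending $K$.

It remains to extend (a), (b), and (c). Relative $\RHom$ between perfect complexes is perfect over $B$, and both it and convolution commute with base change. So if the Ext groups of two complexes on the central fibre vanish in odd degrees, then after shrinking $B$ their dimensions are constant and every morphism extends. Isomorphisms extend to isomorphisms, by properness. This gives (b). It also extends $\eta$, $\mu$, the duality isomorphism, and the morphism $K\rightarrow\cO_{\Delta}[-2]$; for the last we use $\Ext^{\bullet}(K,\cO_{\Delta}[-2])\cong\Ext^{\bullet}(\one,F)$. The fibre of this morphism stays in degrees $\leq1$ by Nakayama's lemma, which gives (a). Finally $\mu\circ\eta F$ remains a nonzero scalar, and (c) holds after rescaling $\mu$.
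\end{prf}

\subsection{From small deformations to arbitrary ones}

Let $M$ be projective, of Picard number at most $20$. We will show that $M$ occurs as one of the $M_t$ above. The method is Verbitsky's~\cite{verbitsky}. We give the argument because we need to control the K\"ahler classes, and to include the periods whose orbits are not dense.

Put $\Lambda:=\rH^2(M,\Z)$, and let $\Pi\subset\Lambda_{\R}$ be the oriented plane spanned by the real and imaginary parts of the holomorphic two-form. Our assumption means that $\Pi$ is not rational, so $W:=\Pi\cap\Lambda_{\Q}$ has dimension zero or one. Let $O_W$ be the identity component of the pointwise stabilizer of $W$ in $O(\Lambda_{\R})$. Let $\Gamma$ be the group of isometries of $\Lambda$ which lie in the identity component of $O(\Lambda_{\R})$ and act trivially on the discriminant group. These are all monodromy operators~\cite[Section~9]{markman11}.

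\begin{lem}
\label{horocycle}
There is a one-parameter unipotent group $\{u_s\}$ of isometries fixing $\Pi$ pointwise, and a class $\kappa$, with the following properties. Every $u_s\kappa$ is a K\"ahler class whose orthogonal projection to $\NS(M)_{\R}$ is ample, and the closure of $\Gamma\cdot\{u_s\}$ contains $O_W$.
\end{lem}

\begin{prf}
The space $\Pi^{\perp}$ has signature $(1,20)$. Consider pairs $(\ell,e)$ in $\Pi^{\perp}$, where $\ell\neq0$ lies on the boundary of the positive cone and $e\in\ell^{\perp}\setminus\R\ell$. They form a connected real analytic manifold, and the nilpotent operators
$$\nu(x):=q(x,\ell)e-q(x,e)\ell$$
span $\so(\Pi^{\perp})$. The orthogonal complement of $\NS(M)_{\R}$ in $\Pi^{\perp}$ is negative definite and nonzero, so on a nonempty open set of pairs the projection $\lambda$ of $\ell$ to $\NS(M)_{\R}$ is ample. By Baire's theorem we can choose a pair in this set such that every rational subspace of $\so(\Lambda_{\R})$ containing $\nu$ contains $\so(\Pi^{\perp})$.

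Put $u_s:=\exp(s\nu)$ and $\kappa:=\lambda+m\ell$. Then
$$u_s\kappa=\lambda+s\,q(\lambda)e+\left(m-s\,q(\lambda,e)-\tfrac{1}{2}s^2q(\lambda)q(e)\right)\ell.$$
Since $q(e)<0$, for $m\gg0$ the projection of this class is ample for every $s$. The class then lies in the positive cone and is positive on all curves, so it is K\"ahler by the criterion of Huybrechts and Boucksom~\cite{boucksom}.

By the theorems of Ratner~\cite{ratner} and Shah~\cite[Proposition~3.2]{shah}, the closure of $\Gamma\cdot\{u_s\}$ contains the identity component of the real points of the smallest $\Q$-subgroup containing $\{u_s\}$. Its Lie algebra $\mathfrak{l}$ is rational, so it contains $\so(\Pi^{\perp})$. Decomposing under $\so(\Pi^{\perp})$ gives
$$\mathfrak{l}=\so(\Pi^{\perp})\oplus(\Pi^{\perp}\otimes\Pi')\oplus\mathfrak{z},\qquad\Pi'\subset\Pi,\quad\mathfrak{z}\subset\wedge^2\Pi.$$
If $\Pi'=0$ then $\Pi$ is the subspace annihilated by $[\mathfrak{l},\mathfrak{l}]$, and is rational, which we have excluded. If $\Pi'$ is a line then $\mathfrak{l}=\so(\Pi^{\perp}\oplus\Pi')$. The line which this annihilates is rational, and hence is spanned by $W$. If $\Pi'=\Pi$ then $\mathfrak{l}=\so(\Lambda_{\R})$. In both of the possible cases $\mathfrak{l}$ contains the Lie algebra of $O_W$.
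\end{prf}

\begin{prp}
\label{global}
For a suitable choice of $(S,H)$ there is a point $t\in B$ with $M_t\cong M$, and an ample class $\omega$ on $M$, such that the sheaves $E_y$ on $M_t$ are $\omega$-slope stable for all $y$.
\end{prp}

\begin{prf}
Start with any $(S,H)$ as in Section~3.2, and identify $\Lambda$ by parallel transport with $\rH^2(M_0,\Z)=U\oplus H^{\perp}$, where $H^{\perp}\subset\rH^2(S,\Z)$. We first arrange that the period plane of $M_0$ contains $W$.

Suppose that $W$ is spanned by $w\in\Lambda$. The lattice $H^{\perp}$ has a summand $U$, and $U\oplus U$ is the lattice of integral $2\times2$ matrices. By the Smith normal form, an element of $SL_2(\Z)\times SL_2(\Z)$ moves $w$ into $H^{\perp}$, and this element lies in $\Gamma$. Now deform $(S,H)$, keeping all curves in $|H|$ integral, until its period plane is spanned by $w$ and a very general positive real vector orthogonal to $H$ and $w$. The new surface again has Picard group $\Z H$. We apply Proposition~\ref{deform} to it.

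Choose $t_{\infty}\in B$ very general among the points whose period plane $\Pi_{\infty}$ contains $W$. Then $\NS(M_{t_{\infty}})=0$. Choose a K\"ahler class $\kappa_{\infty}$ on $M_{t_{\infty}}$ with $q(\kappa_{\infty})=q(\kappa)$. The pairs $(\Pi,\kappa)$ and $(\Pi_{\infty},\kappa_{\infty})$ determine the same orientation of the positive three-spaces of $\Lambda_{\R}$, so an element of $O_W$ takes the first to the second. By Lemma~\ref{horocycle} there are $\gamma_i\in\Gamma$ and K\"ahler classes $\kappa_i$ on $M$ with
$$(\gamma_i\Pi,\gamma_i\kappa_i)\longrightarrow(\Pi_{\infty},\kappa_{\infty}).$$
After a small perturbation, the projection $\omega_i$ of $\kappa_i$ to $\NS(M)_{\R}$ is rational as well as ample. For large $i$, the plane $\gamma_i\Pi$ is the period of a point $t_i\in B$, with $t_i\rightarrow t_{\infty}$. The classes $\gamma_i\kappa_i$ are represented by K\"ahler forms $\varpi_i$ on $M_{t_i}$ converging smoothly to a K\"ahler form on $M_{t_{\infty}}$. The Torelli theorem~\cite[Theorem~1.3]{markman11} says that a parallel transport Hodge isometry taking a K\"ahler class to a K\"ahler class is induced by an isomorphism. Hence $M\cong M_{t_i}$.

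We show that every $E_y$ on $M_{t_i}$ is $\varpi_i$-stable for large $i$. By the Fujiki relation this is the same as $\omega_i$-stability, so a multiple of $\omega_i$ will serve as $\omega$.

Near a point of the diagonal of $\cM\times_B\cM$, generators of the dual of $\cH^1(K_B)$ embed this sheaf, away from the diagonal, as a subbundle of a trivial bundle. The induced metric has seminegative curvature. For $y$ in a small open subset of $\cM$, patch it to an arbitrary metric at a distance from the diagonal. By compactness we obtain metrics on all the bundles $E_y|_{M_{t_i}\setminus\{y\}}$ whose curvature is bounded above by a fixed multiple of $\varpi_i$.

Let $G\subset E_y$ be a nonzero saturated subsheaf of non-negative degree. It is a subbundle outside codimension two. Curvature decreases in subbundles, and plurisubharmonic functions extend across codimension two. So the induced metric on $\det G$ yields a closed positive current in the class $C[\varpi_i]-c_1(G)$, with $C$ independent of $i$, $y$, and $G$. Its mass is at most $C\int\varpi_i^{2n}$. Therefore $c_1(G)$ lies in a fixed bounded, and hence finite, subset of $\frac{1}{r}\Lambda$.

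A nonzero element of this set is not of type $(1,1)$ at $t_{\infty}$, so it is not of type $(1,1)$ at $t_i$ for large $i$. Thus $c_1(G)=0$. By (\ref{c1}) and Lemma~\ref{lattice}, $r$ divides $\rk G$, and so $G=E_y$. (This use of the order of the twist is due to Markman~\cite{markman20}.)
\end{prf}

\section{The construction and basic properties}

\subsection{The category}

We first dispose of Picard number $21$. In that case the algebraic part of $\tL(M)$ has signature $(2,20)$ and its discriminant group has at most two generators, so it contains a copy of $U$~\cite[Corollary~1.13.5]{nikulin}. Then $M$ is birational to a moduli space of stable sheaves on a K3 surface~\cite[Proposition~4]{addington}. By Bayer and Macr\`i~\cite[Theorem~1.2]{bm}, it is isomorphic to a moduli space of Bridgeland stable objects on that surface. Theorem~\ref{main} thus holds with $\cA$ the derived category of the surface.

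From now on $M=M_t$, $F$, and $\omega$ are as in Proposition~\ref{global}. Write $D:=D^b(M,\theta)$. Its ind-completion $\widehat{D}$ is the twisted quasi-coherent derived category. It has a compact generator, and its continuous endofunctors are given by quasi-coherent kernels~\cite{toen}.

\begin{lem}
\label{algebra}
The morphisms $\eta$ and $\mu$ make $F$ an associative algebra in the monoidal $\infty$-category of kernels.
\end{lem}

\begin{prf}
By (c), each power $F^k$ with $k\geq1$ is the sum of one copy of $F$ and of shifts $F[2i]$ with $i>0$. So (b) gives $\Hom(F^k,F)=\C$ for $k\geq1$, and $\Ext^{<0}(F^k,F)=0$ for $k\geq0$.

The scalar $\mu\circ F\eta$ equals one, because $\mu\circ F\eta\circ\eta=\mu\circ\eta F\circ\eta=\eta\neq0$. The two products $F^3\rightarrow F$ agree, because both give the identity when composed with $\eta\eta F$. Thus $F$ is an algebra in the homotopy category. All the mapping spaces from $F^k$ to $F$ are discrete, so the endomorphism operad of $F$ is an ordinary operad, and no higher coherences are needed.
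\end{prf}

Let $\widehat{\cA}$ be the category of left $F$-modules in $\widehat{D}$. It is a $\C$-linear presentable stable $\infty$-category. The forgetful functor $R:\widehat{\cA}\rightarrow\widehat{D}$ is conservative and preserves colimits, and it has a left adjoint $L$ with $RL=F$ (see~\cite[Section~4.2]{lurie}). If $G$ is a compact generator of $\widehat{D}$, then $LG$ is a compact generator of $\widehat{\cA}$.

\begin{dfn}
Let $\cA$ be the dg category of compact objects of $\widehat{\cA}$.
\end{dfn}

\noindent
For $t=0$ this construction returns $D^b(S)$, by the Barr-Beck theorem.

Property (c) says that $R\psi L$ is an isomorphism. As $R$ is conservative and the image of $L$ generates, we conclude that
\begin{equation}
\label{split}
\psi:LR\stackrel{\cong}{\longrightarrow}\id\oplus\id[2]\oplus\cdots\oplus\id[2n-2].
\end{equation}
In particular every object $b$ is a summand of $LRb$. It follows that $R$ is faithful, and that $b$ lies in $\cA$ if and only if $Rb$ lies in $D$.

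\begin{prf}{\bf of Theorem~\ref{main}(1)}
The category is proper because $\RHom(LG,LG)=\RHom(G,FG)$ is finite dimensional. Since $D$ is smooth, its identity functor lies in the thick subcategory generated by $\RHom(G,-)\otimes G$. Hence $LR$ lies in the thick subcategory generated by $\RHom(LG,-)\otimes LG$. By (\ref{split}) so does the identity of $\widehat{\cA}$, which means that $\cA$ is smooth. Comparing (\ref{adj2}) with (b) gives $HH^{\bullet}(\cA)\cong\mathsf{H}$.

Let $\mathsf{S}$ be the Serre functor of $\cA$. The right adjoint of $R$ is $\mathsf{S}L[-2n]$, so that of $F$ is $R\mathsf{S}L[-2n]$. By (a) there is thus an isomorphism $RL[2]\cong R\mathsf{S}L$. Apply (\ref{adj2}) with $\Phi=[2]$ and $\Psi=\mathsf{S}$. The left hand side has no cohomology in negative degrees, so neither does $\RHom(\Phi,\Psi)$, and the natural map is bijective in degree zero. Our isomorphism therefore comes from a morphism $[2]\rightarrow\mathsf{S}$, which is an isomorphism for the same reason as $\psi$.
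\end{prf}

For $y\in M$ we put $P_y:=L(\cO_y)[1-2n]$. By adjunction, the derived fibres of $Rb$ are
\begin{equation}
\label{fibre}
(Rb)|_x\cong\RHom(P_x,b)[1].
\end{equation}
In particular the fibre of $K$ at $(y,x)$ is $\RHom(P_x,P_y)$. By Lemma~\ref{shape}, the cohomology sheaves of $RP_y$ are $E_y$ in degree $0$ and $\cO_y$ in degree $1$.

\subsection{The Mukai lattice}

\begin{prf}{\bf of Theorem~\ref{main}(2)}
Blanc's group $\Kt_0(D)$ is $\Kt(M,\theta)$, with the Hodge structure induced from $\bigoplus_k\rH^{2k}(M,\Q)(k)$, and kernels act on it by the usual cohomological transforms~\cite{moulinos,hotchkiss,perry}. Since $\ch(F)$ is constant over $B$, we have $F_*=R_{0*}L_{0*}$. By Lemma~\ref{lattice}, the image of $F_*$ is the saturated sublattice $R_{0*}\tL$.

By (\ref{split}), $L_*R_*$ is multiplication by $n$ on every additive invariant of $\cA$. So the kernel of $R_*$ on $\Kt_0(\cA)$ is the torsion subgroup. The image of $R_*$ contains that of $F_*$, and is contained in its saturation because $nR_*=F_*R_*$. Hence $R_{0*}^{-1}R_*$ is an isomorphism $\tH(\cA,\Z)\cong\tL$. It takes $L_*x$ to $L_{0*}x$, and in particular $[P_y]$ to $v$. It is an isometry, because $\chi(L_*x,L_*x')=\chi(x,F_*x')$, and likewise for $L_{0*}$.

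Rationally, the topological K-theory, the filtered periodic cyclic homology, and the Chern character of $\cA$ are retracts of those of $D$. So $\tH(\cA,\Z)$ is a sub-Hodge structure of $\Kt(M,\theta)$. The rank and $c_1$ are morphisms of Hodge structures, up to Tate twist. Thus $c_1\circ R_*:v^{\perp}\rightarrow\rH^2(M,\Z)$ is a Hodge isometry. It is the parallel transport of (\ref{mukai}), so its inverse is Markman's embedding.

Finally, suppose that $a\in N(\cA)$ is orthogonal to the class of every object. Testing against $P_y$ gives $a\in v^{\perp}$. Testing against the images under $L$ of twisted line bundles on smooth curves shows that $c_1(R_*a)$ has degree zero on all such curves, so $a=0$. As $N(\cA)$ is nondegenerate, the classes of objects span a sublattice of finite index, and this sublattice is the numerical Grothendieck group.
\end{prf}

\section{Stability conditions}

\subsection{Two bounded t-structures}

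For a twisted sheaf or complex $G$ put $\deg G:=q(c_1(G),\omega)$. This is a positive multiple of the usual degree. Let $\cT$ consist of the sheaves all of whose nonzero torsion-free quotients have positive degree. Let $\cF$ consist of the torsion-free sheaves all of whose subsheaves have degree $\leq0$. Then $(\cT,\cF)$ is a torsion pair in $\mathrm{Coh}(M,\theta)$, and every $E_y$ lies in $\cF$.

\begin{lem}
\label{amplitude}
For every sheaf $G$ we have $FG\in D^{\leq1}$ and $\cH^1(FG)\in\cT$. If $G\in\cT$, then $FG\in D^{\leq0}$.
\end{lem}

\begin{prf}
The kernel $F$ is an extension of $\cO_{\Delta}[2n-2]$ by $E[2n-1]$. Hence $FG\in D^{\leq1}$, and $\cH^1(FG)$ is the top direct image of $p_1^*G\otimes E$ under $p_2$. For $G'\in\cF$, Grothendieck duality gives
$$\Hom(\cH^1(FG),G')=\Hom(p_1^*G\otimes E,p_2^*G').$$
A nonzero element on the right is generically nonzero, so it gives nonzero maps $E_y\rightarrow G'$ for all $y$ in an open set. By stability, each of these $E_y$ is the double dual of a Jordan-H\"older factor of the slope zero part of $G'$. This is impossible, as there are finitely many such double duals and $E_y$ is singular exactly at $y$. So $\cH^1(FG)\in\cT$.

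Since $F[2-2n]$ is right adjoint to $F$, we also have
$$\Hom(\cH^1(FG),\cO_x)=\Hom(G,F(\cO_x)[1-2n])=\Hom(G,E_x).$$
If $G\in\cT$, this vanishes for all $x$.
\end{prf}

The next lemma uses Polishchuk's method of inducing t-structures~\cite{polishchuk}.

\begin{lem}
\label{induce}
Let $\cU$ be an extension closed subcategory with $D^{\leq-1}\subset\cU\subset D^{\leq0}$ and $F\cU\subset\cU$. Then $\cU$ and $R^{-1}\cU$ are the aisles of bounded t-structures on $D$ and $\cA$, for which $R$ is t-exact.
\end{lem}

\begin{prf}
An object of $D^{\leq0}$ lies in $\cU$ if and only if its $\cH^0$ does, and the sheaves in $\cU$ are closed under quotients and extensions. Since $\mathrm{Coh}(M,\theta)$ is noetherian, they form a torsion class. So $\cU$ is the aisle of the corresponding tilt~\cite{hrs}. Extend this t-structure to $\widehat{D}$ by ind-completion.

Give $\widehat{\cA}$ the t-structure whose aisle is generated by $L\cU$ under colimits and extensions~\cite[Proposition~1.4.4.11]{lurie}. Then $R$ is left t-exact by adjunction. It is right t-exact because it preserves colimits and $RL\cU\subset\cU$. If $b\in\cA$, then $R$ takes the truncations of $b$ to those of $Rb$, which lie in $D$. So the truncations of $b$ lie in $\cA$. Boundedness and the description of the aisle follow because $R$ is conservative.
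\end{prf}

We apply this to two subcategories. Let $\cU_{\min}$ be the extension closure of $D^{\leq-1}$ and $F(D^{\leq-1})$, and let
$$\cU_{\max}:=\{G\in D^{\leq0}\;|\;FG\in D^{\leq0}\}.$$
Both are preserved by $F$, because $FF\cong\bigoplus_{i=0}^{n-1}F[2i]$. Lemma~\ref{amplitude} gives
\begin{equation}
\label{sandwich}
D^{\leq-1}\subset\cU_{\min}\subset\{G\in D^{\leq0}\;|\;\cH^0(G)\in\cT\}\subset\cU_{\max}\subset D^{\leq0}.
\end{equation}
Let $\cC\subset\cA$ be the heart with aisle $R^{-1}\cU_{\max}$. Since $\cU_{\max}[1]\subset\cU_{\min}\subset\cU_{\max}$, the other t-structure is the tilt of $\cC$ at a torsion pair $(\cV,\cW)$, where $\cV=\cC\cap R^{-1}\cU_{\min}$. For $b\in\cC$, the complex $Rb$ is concentrated in degrees $-1$ and $0$. From (\ref{sandwich}) and t-exactness we read off:
\begin{itemize}
\item if $b\in\cV$, then $\cH^{-1}(Rb)\in\cF$ and $\cH^0(Rb)\in\cT$,
\item if $b\in\cW$, then $Rb$ is a sheaf.
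\end{itemize}

\begin{lem}
\label{depth}
Suppose that $b\in\cA$ is nonzero and $Rb$ is a sheaf. Then the support of $Rb$ has codimension at most one, and $\Hom(P_x[1],b)=0$ for all $x$.
\end{lem}

\begin{prf}
By (\ref{fibre}) and the faithfulness of $R$,
$$\Tor_j(Rb,\cO_x)=\Hom(P_x[j-1],b)\subset\Hom(RP_x[j-1],Rb).$$
The top cohomology sheaf of $RP_x$ is $\cO_x$, in degree one. So the right hand side vanishes for $j\geq3$, and $Rb$ has projective dimension at most two at $x$. Since $2n>2$, it has positive depth there. For $j=2$ the right hand side is $\Hom(\cO_x,Rb)$, which therefore vanishes too. Thus $Rb$ has projective dimension at most one everywhere, and both claims follow.
\end{prf}

\subsection{The central charge}

For $b\in\cA$ write $\rk b$ and $\deg b$ for the rank and degree of $Rb$. Regard $\omega$ as an element of $v^{\perp}$, and define
$$Z(b):=\rk b+i\deg b=(v+i\omega,[b])\in\Z[i].$$
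A nonzero object $b\in\cV$ has $\deg b\geq0$. If equality holds then $\cH^0(Rb)$ is supported in codimension at least two. Lemma~\ref{depth} then forces $\cH^{-1}(Rb)\neq0$, so $\rk b<0$. A nonzero object $b\in\cW$ has $\rk b\geq0$, and by the same lemma $\deg b>0$ if $\rk b=0$.

\begin{lem}
\label{torsionpair}
The following subcategories form a torsion pair in $\cC$:
\begin{align*}
\cX&:=\{b\in\cC\;|\;\mbox{every nonzero quotient of $b$ lying in $\cW$ has degree $>0$}\},\\
\cY&:=\{b\in\cW\;|\;\mbox{every subobject of $b$ has degree $\leq0$}\}.
\end{align*}
\end{lem}

\begin{prf}
We have $\Hom(\cX,\cY)=0$ because $\cW$ is closed under subobjects. Let $b\in\cC$. For each quotient $b''\in\cW$ of $b$, the sheaf $Rb''$ is a quotient of $\cH^0(Rb)$, so its degree is bounded below and its rank is bounded above. Choose $b''$, possibly zero, of minimal degree, and subject to this of maximal rank. Let $b'$ be the kernel.

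If $c\subset b''$ had positive degree, then the maximal quotient of $b''/c$ lying in $\cW$ would have smaller degree than $b''$, since objects of $\cV$ have degree $\geq0$. So $b''\in\cY$.

If $c\in\cW$ is a quotient of $b'$ with $\deg c\leq0$, then $b$ has a quotient which is an extension of $b''$ by $c$, and which thus lies in $\cW$. The choice of $b''$ gives $\deg c=\rk c=0$, so $c=0$. Hence $b'\in\cX$.
\end{prf}

Let $\cB:=\langle\cY[1],\cX\rangle$ be the tilted heart. It contains $\cV$. For $b\in\cB$, the complex $Rb$ is again concentrated in degrees $-1$ and $0$.

\begin{prf}{\bf of Theorem~\ref{main}(3)}
We show that $\sigma:=(Z,\cB)$ is a stability condition in the sense of~\cite{bridgeland}. An object of $\cB$ is an iterated extension of an object of $\cY[1]$, an object of $\cV$, and an object of $\cW$ which is zero or of positive degree. So for nonzero $b\in\cB$ we have $\deg b\geq0$, and
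\begin{equation}
\label{boundary}
\deg b=0\quad\Longrightarrow\quad\rk b<0\ \mbox{ and }\ \mathrm{codim}\,\mathrm{Supp}\,\cH^0(Rb)\geq2.
\end{equation}
Thus $Z$ is a stability function on $\cB$.

Consider a chain of proper surjections $b\rightarrow b_1\rightarrow b_2\rightarrow\cdots$ in $\cB$. The degrees eventually become constant, and from then on the ranks increase strictly. But $\cH^0(Rb)$ surjects onto $\cH^0(Rb_j)$, so $\rk b_j\leq\rk\cH^0(Rb)$. Hence $\cB$ is noetherian. Since $\deg$ takes integer values, Harder-Narasimhan filtrations exist~\cite[Proposition~4.10]{macrischmidt}.

The lattice $N(\cA)$ has exactly two positive directions, and $v$ and $\omega$ span a positive plane. So the kernel of $Z$ in $N(\cA)_{\R}$ is negative definite. A stable object $b$ has $\Ext^{<0}(b,b)=0$ and $\Hom(b,b)=\C$, so Serre duality gives $[b]^2\geq-2$. It also has $|Z(b)|\geq1$. The quadratic form $a^2+2|Z(a)|^2$ is therefore non-negative on stable objects and negative definite on the kernel of $Z$. As $Z$ is discrete, semistable objects have finite Jordan-H\"older filtrations, and the support property follows.
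\end{prf}

\subsection{The moduli space}

\begin{lem}
\label{simple}
For every $y\in M$, the object $P_y[1]$ is a simple object of $\cB$.
\end{lem}

\begin{prf}
The complex $RP_y[1]=F(\cO_y)[2-2n]$ lies in $D^{\leq0}$, and by (\ref{split}) it lies in $\cU_{\max}$. For $G\in\cU_{\max}$ we have
$$\Hom(G[1],RP_y[1])=\Hom(FG[1],\cO_y)=0.$$
So $P_y[1]\in\cC$. By Lemma~\ref{depth} it has no nonzero maps to $\cW$, so it lies in $\cV\subset\cB$.

We have $Z(P_y[1])=-r$. Let $c$ be a proper nonzero subobject in $\cB$. Both $c$ and the quotient have degree zero. By (\ref{boundary}), $\cH^{-1}(Rc)$ has degree zero and rank strictly between $0$ and $r$. But it is a subsheaf of $\cH^{-1}(RP_y[1])=E_y$, which is stable. This is a contradiction.
\end{prf}

To see that there are no other objects of this class we adapt an argument of Mukai, in the form given by Kaledin, Lehn, and Sorger~\cite{kls}. The Chern class calculation is due to Markman~\cite{markman02}.

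\begin{prf}{\bf of Theorem~\ref{main}(4)}
Up to shift, the semistable objects of class $v$ are the objects $b\in\cB$ of class $-v$. Suppose that such a $b$ is not isomorphic to any $P_x[1]$. By Lemma~\ref{simple}, a nonzero map between $b$ and $P_x[1]$ in either direction would be an isomorphism, so there are none. By Serre duality $\RHom(P_x[1],b)$ is then concentrated in degree one, for all $x$. By (\ref{fibre}), $Rb[-1]$ is a twisted vector bundle of rank $r=2n-2$. It has the same Chern character as $RP_y$, so $c_{2n}(RP_y)=0$.

We compute this class directly. Let $\pi$ be the blow-up of $M$ at $y$, with exceptional divisor $Y\cong\mathbb{P}^{2n-1}$ and hyperplane class $\zeta$ on $Y$. After restricting (\ref{local}) to $\{y\}\times M$ and pulling back, the first map factors through a subbundle $\cO(Y)$ and the second surjects onto $\cO(-Y)$. It follows that in K-theory
$$\pi^*[RP_y]=[E']+[\cO_Y(Y)]-[\cO_Y]=[E']+[\cO(Y)]+[\cO(-Y)]-2[\cO].$$
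Here $E'$ is a twisted bundle of rank $r$, and $E'|_Y$ is the middle cohomology of $\cO_Y(-1)\rightarrow\cO_Y^{\oplus2n}\rightarrow\cO_Y(1)$. Thus $c(E'|_Y)=(1-\zeta^2)^{-1}$, and
$$\int c_{2n}(RP_y)=-\int c_{2n-2}(E')\,Y^2=\int_Y\zeta^{2n-1}=1.$$
This contradiction shows that the semistable objects of class $v$ and phase zero are exactly the $P_y$. They are stable, and they are pairwise non-isomorphic because $\Hom(P_x,P_y)=0$ for $x\neq y$.

The objects of $\cA$ without negative self-extensions form an algebraic stack, locally of finite type~\cite{tv}. The functor $L$ makes the $P_y$ into a twisted family, that is, a morphism to this stack from a $\mathbb{G}_m$-gerbe over $M$. The morphism is injective on points and bijective on automorphism groups.

Consider the Kodaira-Spencer map $T_yM\rightarrow\Ext^1(P_y,P_y)$. If a nonzero tangent vector gave the trivial family, then the restriction of $K$ to $\{y\}\times\mathrm{Spec}\,\C[\varepsilon]$ would have top cohomology $\C[\varepsilon]$. But $\cH^2(K)=\cO_{\Delta}$, so this cohomology is $\C$. The map is thus injective, and by (\ref{local}) both sides have dimension $2n$. Since $M$ is smooth, the morphism is \'etale. It is therefore an open immersion, and its image consists of the semistable objects. This completes the proof of the theorem.
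\end{prf}

\section{Generalized K3 surfaces}

\subsection{Surjectivity of the period map}

\begin{prf}{\bf of Theorem~\ref{periods}}
Choose a primitive $v\in N_{\varphi}$ of positive square, and write $v^2=2n-2$. The group $O(\tL)$ is transitive on primitive vectors of a given square, so we may identify $(\tL,v)$ with the pair of Section~3.2. The period map is surjective on each component of the moduli space of marked hyperk\"ahler manifolds~\cite{huybrechts99}. So there is a deformation $M$ of $M_0$ with period $\varphi\in v^{\perp}\otimes\C$, and $\tL(M)$ is $\tL$ with the Hodge structure defined by $\varphi$. As $\varphi$ is polarizable, $\NS(M)=N_{\varphi}\cap v^{\perp}$ contains a class of positive square, and so $M$ is projective~\cite{huybrechts99}. Theorem~\ref{main} now provides $\cA$ and $\sigma$.

For the last statement we use Bridgeland's covering theorem, as extended by Bayer~\cite{bayer} to $2$-Calabi-Yau categories with finitely generated numerical Grothendieck group. Let $\mathcal{P}_0$ be the set of central charges on this group whose kernel is negative definite and contains no $(-2)$-class. The theorem says that the stability conditions with central charge in $\mathcal{P}_0$ form a covering space of $\mathcal{P}_0$. This covering space contains a small deformation of $\sigma$, so it is nonempty. The set $\mathcal{P}_0$ has two connected components, exchanged by complex conjugation, and it contains $(\Omega,-)$. The result follows.
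\end{prf}

\begin{rmk}
Every even positive definite lattice of rank two embeds primitively in $\tL$, and the periods orthogonal to it form a $20$-dimensional family. For the very general member, $N_{\varphi}$ is this lattice. It has no isotropic vectors, so $\cA$ is not the derived category of any K3 surface, twisted or otherwise.
\end{rmk}

\subsection{Mirror symmetry}

The period of a generalized Calabi-Yau structure on a K3 surface is either a $B$-field transform of a holomorphic two-form, or a multiple of $\exp(B+i\omega)$ with $\omega$ symplectic~\cite{huybrechts05}. In the first case $N_{\varphi}$ contains the class of a point, which is isotropic. So the very general periods of the last remark are all of symplectic type.

Theorem~\ref{periods} answers Sawon's question at the level of periods, and only for polarizable ones. We have not shown that $\cA$ is independent of the choices made in its construction, and we have not compared it with a category of branes.

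\begin{que}
Is $\cA$ determined up to equivalence by its oriented Mukai Hodge structure, as are the Kuznetsov components of cubic fourfolds~\cite{gz}? When $\varphi=\exp(B+i\omega)$, is $\cA$ a model over $\C$ for the derived Fukaya category of the symplectic K3 surface with $B$-field?
\end{que}

\end{document}
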